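\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dn}{dn}

\newtheorem{them}{Theorem}[section]
\newtheorem{lem}[them]{Lemma}
\newtheorem{corol}[them]{Corollary}
\newtheorem{pro}[them]{Proposition}
\newtheorem{Def}[them]{Definition}
\newtheorem{Rema}[them]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The fastest incompressible flow for KPP travelling waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $c^*(q)$ be the minimal speed of pulsating travelling waves of
$u_t+q\cdot\nabla u=\Delta u+f(u)$, where $f$ is of KPP type and $q$ is a
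periodic incompressible flow with zero mean. We ask which flow of a given
kinetic energy makes $c^*(q)$ largest. In the plane we solve this problem for
all values of the energy, the periods and the reaction rate. The maximizer is
unique up to translation, it is a shear flow, and its profile is a cnoidal
wave of the Korteweg--de Vries equation. The maximal speed is given by elliptic
integrals, and it also bounds the spreading speed in flows that are not
periodic in the direction of propagation. In every dimension, and under $L^p$
constraints, we obtain an exact formula for the supremum of $c^*(q)$. It shows
that the planar result is a borderline one: in three dimensions, and in the
plane for $p<2$, intermittent jets can be faster than all shear flows.
\end{abstract}

\section{Introduction}

The advance of a flame, of an autocatalytic reaction or of an invading species
is commonly modelled by a travelling wave of a reaction-diffusion equation. In
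a uniform medium the speed has been known since the work of Fisher and of
Kolmogorov, Petrovsky and Piskunov (KPP). In a periodic medium it depends on
the spatial pattern, and a basic aim of the theory is to understand which
patterns make the wave fast; see the survey of Xin \cite{Xin}. Berestycki and
Hamel \cite{BH}, Weinberger \cite{W} and Berestycki, Hamel and Nadirashvili
\cite{BHN} proved that a minimal speed $c^*$ exists and expressed it through the
principal eigenvalues of a family of nonsymmetric operators. Their formula does
not by itself say which medium is the fastest.

In ecology the heterogeneity lies in the growth rate, as in the model of
Shigesada, Kawasaki and Teramoto \cite{SKT}. For $u_t=u_{xx}+b(x)u(1-u)$, Liang,
Lin and Matano \cite{LLM} showed that a periodic array of Dirac masses maximizes
$c^*$ among all $b\geq0$ with a given period and mean. Nadin \cite{N} proved a
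rearrangement inequality for $c^*$, and other constraints were studied by Xiao
and Mori \cite{XM} and by Ito \cite{I}. These results concern coefficients that
depend on one variable. They do not carry over to general planar media, where
the rearrangement inequality fails \cite{N} and the speed is unbounded under a
constraint on the mean \cite{LLM2}.

In combustion the main heterogeneity is the motion of the fluid, and the
question is how much a flow of a given intensity can accelerate a flame. The
standard model is
\begin{equation}\label{eq}
u_t+q\cdot\nabla u=\Delta u+f(u)\quad\hbox{in }\R^N,\qquad \nabla\cdot q=0 ,
\end{equation}
which is nontrivial only for $N\geq2$. Much is known when one fixed flow is
multiplied by a large amplitude. The speed then grows linearly for shear and
percolating flows \cite{ABP,B,CKOR,He,KR}, and like the fourth root of the
amplitude for planar cellular flows \cite{ABP,NR}. Zlato\v s \cite{Z} found the
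limit of the ratio of speed to amplitude for every periodic flow, and Ryzhik and
Zlato\v s \cite{RZ} compared the speed in the plane with the square root of the
effective diffusivity. Thus shear flows, along with many other flows, achieve
the best possible order of growth. To our knowledge it has not been known
whether they are actually the fastest, nor what the largest speed is.

The present paper treats the variational problem
\[
\underset{q}{\hbox{Maximize }}\;c^*(q)
\]
among all periodic incompressible flows with zero mean that satisfy
\[
\frac1{|\mathcal C|}\int_{\mathcal C}|q|^2\leq A^2 ,
\]
where $\mathcal C$ is the period cell and $A>0$ is given. We solve it
completely for $N=2$. For waves moving in the $x$-direction, the only maximizer
up to translation is the shear flow $q=(h(y),0)$ with
\begin{equation}\label{hintro}
h(y)=a\big(\dn(\gamma y,\kappa)+\kappa\cn(\gamma y,\kappa)\big)^2-b ,
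\end{equation}
where the constants are specified in Theorem \ref{T1}. No symmetry of the
competing flows is assumed, and no parameter has to be small or large.

The difficulty is that a flow may spend its energy unevenly along the path of
the wave, for instance on short and strong jets. In the problem of \cite{LLM}
concentration is always profitable. Here we show that it is profitable exactly
when it gains from the nonconvexity of a certain function of one variable, and
this leads to a formula for the supremum of $c^*$ in all dimensions (Theorem
\ref{T3}). For the kinetic energy in the plane that function is convex, owing to
an identity between elliptic integrals. In three dimensions, or under a weaker
norm, convexity can fail and shear flows can be beaten.

Some of our tools are classical. The upper estimate uses an exponential weight
in the manner of Agmon \cite{Ag} and Davies \cite{D}. The lower estimate is one
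half of a variational principle of Donsker--Varadhan and Holland type
\cite{DV,Ho}; compare \cite{N}. Sharp bounds for a ground state energy in terms
of a norm of the potential go back to Keller \cite{Ke} on the line, and to Kato
\cite{Ka}, Ungar \cite{U} and Blumenson \cite{Bl} for Hill's equation (see
\cite{MW}). We claim no novelty for the one-dimensional eigenvalue bounds used
below. We prove them because we need the cases of equality and the convexity of
the optimal bound. What is new is the reduction of the problem for general
flows to these bounds without any loss, and the results that follow from it.

Section 2 contains the notation and the statements. Section 3 deals with Hill's
operator. In Section 4 we estimate the principal eigenvalue associated with
\eqref{eq}, and in Section 5 we maximize the minimal speed. Section 6 treats
flows that are non-periodic or time-dependent. Two lemmas, needed in Sections 3
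and 6, are proved in Section 7.

\section{Notation and main results}

\subsection{Basic notation}

Let $N\geq2$ and write $z=(x,y)\in\R\times\R^{N-1}$ and $e_1=(1,0,\dots,0)$. We
fix $L>0$, $A>0$ and a function $f$ on $[0,1]$ that has a H\"older continuous
derivative, is nonincreasing near $1$, and satisfies
\[
f(0)=f(1)=0,\qquad 0<f(u)\leq\alpha u\quad(0<u<1),\qquad \alpha:=f'(0).
\]

\begin{Def}
For $\ell>0$, $\mathcal Q(\ell)$ is the set of vector fields
$q=(q_1,\dots,q_N)$ on $\R^N$ with H\"older continuous first derivatives that
are $\ell$-periodic in $x$, $L$-periodic in each component of $y$, divergence
free and of zero mean. A \textbf{shear flow} is such a field of the form
$(v(y),0)$.
\end{Def}

Put $\T=(\R/L\Z)^{N-1}$. We write $\av{\cdot}$ for the average over $y\in\T$ and
$\Av{\cdot}$ for the average over the period cell. All norms $\|\cdot\|_p$ are
taken with respect to these normalized measures. For $q\in\mathcal Q(\ell)$ the
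flux $\av{q_1(x,\cdot)}$ is independent of $x$, because $\nabla\cdot q=0$. Hence
\begin{equation}\label{flux}
\av{q_1(x,\cdot)}=0\quad\hbox{for every }x .
\end{equation}

For $\xi\in\R^N$ let $k(\xi,q)$ be the \textbf{principal eigenvalue} of
\begin{equation}\label{eig}
\Delta\psi-(q+2\xi)\cdot\nabla\psi+(\alpha+|\xi|^2+q\cdot\xi)\psi=k(\xi,q)\psi ,
\end{equation}
that is, the unique number for which there is a positive periodic solution
$\psi$. A \textbf{pulsating travelling wave} with speed $c$ in the direction of
a unit vector $e$ is a solution $u=U(z\cdot e-ct,z)$ of \eqref{eq}, with $U$
periodic in its second argument, $U(-\infty,\cdot)=1$ and $U(+\infty,\cdot)=0$.
We use the following known result.

\begin{pro}[\cite{BH,BHN,W}]
For $q\in\mathcal Q(\ell)$, a pulsating travelling wave with speed $c$ in the
direction $e$ exists if and only if $c\geq c^*(q,e)$, where
\begin{equation}\label{cstar}
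c^*(q,e)=\min_{\lambda>0}\frac{k(\lambda e,q)}{\lambda}.
\end{equation}
\end{pro}

We abbreviate $c^*(q)=c^*(q,e_1)$. For $V\in C(\T)$ let
\[
\mu(V)=\max\big\{\av{Vw^2-|\nabla w|^2}\ \big|\ w\in H^1(\T),\ \av{w^2}=1\big\}
\]
be the largest eigenvalue of $\Delta_y+V$. We call the positive maximizer the
ground state. For a shear flow $q=(v(y),0)$,
\begin{equation}\label{shear}
k(\lambda e_1,q)=\alpha+\lambda^2+\mu(\lambda v).
\end{equation}

Let $1\leq p<\infty$ and $p>(N-1)/2$. For $r\geq0$ set
\[
m_p(r)=\sup\{\mu(V)\mid V\in C(\T),\ \av V=0,\ \|V\|_p\leq r\}.
\]
Smooth $V$ give the same supremum. It is finite, since the H\"older and
Gagliardo--Nirenberg inequalities give
$\av{Vw^2}\leq Cr\|w\|_{H^1}^{(N-1)/p}$ when $\av{w^2}=1$. The function $m_p$ is
nondecreasing, vanishes only at $r=0$, and is convex, being the supremum of the
convex functions $r\mapsto\mu(rV)$ over $\av V=0$, $\|V\|_p\leq1$. In particular
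it is continuous.

\begin{Def}\label{DefLambda}
For $B>0$ and $s\geq0$, $\Lambda_B(s)$ is the unique positive solution $\Lambda$ of
\[
\Lambda^2+m_p(\Lambda s^{1/p})=B ,
\]
and $\widehat\Lambda_B$ is the greatest convex function on $[0,\infty)$ that lies
below $\Lambda_B$.
\end{Def}

The function $\Lambda_B$ is continuous and nonincreasing, with
$\Lambda_B(0)=\sqrt B$. The value $\widehat\Lambda_B(s)$ is the infimum of
$\sum\theta_i\Lambda_B(s_i)$ over all finite convex combinations
$\sum\theta_is_i=s$. Being convex and bounded, $\widehat\Lambda_B$ is
nonincreasing. Also $\widehat\Lambda_B(s)\geq\frac12\Lambda_B(2s)>0$, since the
points $s_i\leq2s$ carry at least half of the weight.

Finally, let $\sn,\cn,\dn$ be the Jacobi functions and $K,E$ the complete
elliptic integrals of modulus $\kappa\in(0,1)$. With $\gamma=4K/L$ we define
\begin{equation}\label{ell}
\begin{gathered}
\mu_\kappa=\gamma^2\Big(1-\frac EK\Big),\qquad
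D_\kappa=(1+\kappa^2)\gamma^2-2\mu_\kappa,\\
G_\kappa=\frac{(1+\kappa^2)\gamma^2\mu_\kappa+\kappa^2\gamma^4}{3}-\mu_\kappa^2,\\
W_\kappa(y)=\dn(\gamma y)+\kappa\cn(\gamma y),\qquad
V_\kappa=\frac{\gamma^2}2\big(W_\kappa^2-\av{W_\kappa^2}\big).
\end{gathered}
\end{equation}
The function $W_\kappa$ is positive and $L$-periodic. By Landen's transformation
it is a multiple of a single $\dn$ function of modulus $2\sqrt\kappa/(1+\kappa)$,
so $V_\kappa$ is a cnoidal wave. We will see that $\av{V_\kappa^2}=G_\kappa$ and
$D_\kappa>0$.

\subsection{Main results}

Our main theorem solves the variational problem in the plane.

\begin{them}[Optimal flow]\label{T1}
Let $N=2$. There is exactly one $\kappa\in(0,1)$ such that
\begin{equation}\label{kappa}
\frac{G_\kappa}{A^2}+\frac{2G_\kappa}{D_\kappa}-\mu_\kappa=\alpha .
\end{equation}
For this $\kappa$ put
\[
h=\frac{A}{\sqrt{G_\kappa}}\,V_\kappa,\qquad
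\bar c=2\sqrt{G_\kappa}\,\Big(\frac1A+\frac A{D_\kappa}\Big).
\]
\begin{enumerate}
\item[{\rm(i)}] For every $\ell>0$ and every $q\in\mathcal Q(\ell)$ with
$\|q\|_2\leq A$,
\[
c^*(q)\leq\bar c .
\]
Equality holds if and only if $q=(h(y-y_0),0)$ for some $y_0\in\R$.
\item[{\rm(ii)}] If moreover $\ell=L$, then $c^*(q,e)\leq\bar c$ for every unit
vector $e$. The inequality is strict unless $e$ is parallel to a coordinate axis.
\end{enumerate}
\end{them}

\begin{corol}\label{C1}
The maximal speed satisfies
\[
\bar c\leq2\sqrt{\alpha\Big(1+\frac{A^2L^2}{4\pi^2}\Big)}
\qquad\hbox{and}\qquad
\bar c\leq2\sqrt\alpha+(\alpha L^2)^{1/4}A .
\]
\end{corol}

The bound $\bar c$ does not depend on periodicity in $x$. To state this, we say
that a flow $q(t,x,y)$ has \textbf{spreading speed at most $c$} if
\[
\lim_{t\to\infty}\ \sup_{x\geq c't,\ y\in\R}u(t,x,y)=0\qquad\hbox{for all }c'>c
\]
whenever $u$ solves \eqref{eq} with continuous initial data $0\leq u_0\leq1$
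that vanish on a half-plane $\{x\geq x_0\}$.

\begin{them}[Spreading speed]\label{T2}
Let $N=2$. Let $q(t,x,y)$ be a $C^1$ field, bounded together with its first
derivatives, divergence free and $L$-periodic in $y$, with
$\av{q_1(t,x,\cdot)}=0$. There is an absolute constant $\delta>0$ such that the
following hold.
\begin{enumerate}
\item[{\rm(i)}] Suppose that $\av{q_1(t,x,\cdot)^2}\leq s(x)$ for all $t,x$,
where $s$ is bounded and continuous and
\[
\limsup_{X\to\infty}\frac1X\int_0^Xs(x)\,dx\leq A^2 .
\]
Then $q$ has spreading speed at most $\bar c$.
\item[{\rm(ii)}] Suppose that, for every $t$, the field $q(t,\cdot)$ is also
$L$-periodic in $x$, has zero mean and satisfies $\|q(t,\cdot)\|_2\leq A$. If
$\alpha L^2\leq\delta$, then $q$ has spreading speed at most $\bar c$.
\item[{\rm(iii)}] If $\alpha L^2\geq1/\delta$ and $A\geq\sqrt\alpha$, then the
conclusion of {\rm(ii)} fails for some time-periodic flow of the kind described
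there.
\end{enumerate}
\end{them}

For a steady flow, (i) only asks that the mean square velocity along the path of
the wave be at most $A^2$.

We turn to general $N$ and $p$. Define
\[
S_p(A)=\sup\{c^*(q)\mid \ell>0,\ q\in\mathcal Q(\ell),\ \|q\|_p\leq A\},
\]
and let $S_p^{\rm sh}(A)$ be the same supremum taken over shear flows only.

\begin{them}[Maximal speed in any dimension]\label{T3}
Let $N\geq2$, $1\leq p<\infty$ and $p>(N-1)/2$. Then
\begin{equation}\label{formula}
S_p(A)=\inf_{B>0}\frac{\alpha+B}{\widehat\Lambda_B(A^p)} .
\end{equation}
\end{them}

The lower bound in \eqref{formula} is produced by flows that consist of long
stretches of shear flow joined by short transition layers. In general one shear
profile is not enough, so neither the dimension nor the norm in Theorem
\ref{T1} is incidental.

\begin{corol}[Symmetry breaking]\label{C2}
We have $S_p(A)>S_p^{\rm sh}(A)$ for all sufficiently small $A>0$ in each of the
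following cases:
\begin{enumerate}
\item[{\rm(i)}] $N=2$ and $1\leq p<2$;
\item[{\rm(ii)}] $N=3$, $p=2$, and $\alpha L^2$ exceeds an absolute constant.
\end{enumerate}
\end{corol}

The case $p=1$ is the closest analogue of the constraint in \cite{LLM}, and here
Dirac masses reappear.

\begin{corol}\label{C3}
Let $N=2$, $a=AL/4$ and $g=(1+\sqrt5)/2$. Then
$S_1^{\rm sh}(A)=2\sqrt{\alpha(1+a^2)}$, and this value is approached as the
profile tends to $\frac{AL}2\sum_{j\in\Z}(-1)^j\delta_{jL/2}$. Moreover,
\[
S_1(A)=\begin{cases}
2\sqrt{\alpha(1+a^2)} & \hbox{if }a\geq\sqrt g,\\[2pt]
2\sqrt\alpha\,\big/\big(1-g^{-5/2}a\big)\ >\ S_1^{\rm sh}(A) & \hbox{if }a<\sqrt g .
\end{cases}
\]
\end{corol}

\begin{Rema}
We do not determine whether $S_p=S_p^{\rm sh}$ in the plane for $2<p<\infty$, nor
the largest speed of time-dependent flows when $\alpha L^2>\delta$.
\end{Rema}

\section{Hill's operator with a potential of given norm}

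In this section $N=2$, $p=2$ and $\T=\R/L\Z$. We write $m=m_2$. Since $K$ and
$K-E$ have positive derivatives, $\mu_\kappa=16K(K-E)/L^2$ is a diffeomorphism
from $(0,1)$ onto $(0,\infty)$. We may therefore define a function $G$ on
$[0,\infty)$ by $G(\mu_\kappa)=G_\kappa$ and $G(0)=0$. It is continuous.

Put $\sigma_\kappa(y)=\kappa\gamma\sn(\gamma y)$ and $\nu=(1+\kappa^2)\gamma^2$.
Then $\av{\sigma_\kappa}=0$, and $\av{\sigma_\kappa^2}=\mu_\kappa$ because the mean
of $\dn^2$ is $E/K$. Furthermore,
\begin{equation}\label{sn}
\sigma_\kappa'^2=\sigma_\kappa^4-\nu\sigma_\kappa^2+\kappa^2\gamma^4,\qquad
\sigma_\kappa''=2\sigma_\kappa^3-\nu\sigma_\kappa .
\end{equation}
Averaging the first identity, and the second one multiplied by $\sigma_\kappa$, we
get
\[
\av{\sigma_\kappa'^2}=\av{\sigma_\kappa^4}-\nu\mu_\kappa+\kappa^2\gamma^4
=\nu\mu_\kappa-2\av{\sigma_\kappa^4}.
\]
It follows that
\begin{equation}\label{energy}
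\av{\sigma_\kappa'^2+\sigma_\kappa^4}=\tfrac13(\nu\mu_\kappa+\kappa^2\gamma^4)
=G_\kappa+\mu_\kappa^2 .
\end{equation}
The next lemma is proved in Section 7.

\begin{lem}\label{Lquartic}
Among all $\sigma\in H^1(\T)$ with $\av\sigma=0$ and $\av{\sigma^2}=\mu_\kappa$,
the minimum of $\av{\sigma'^2+\sigma^4}$ is attained exactly at the translates of
$\sigma_\kappa$.
\end{lem}

\begin{pro}\label{Phill}
Let $V\in C(\T)$, $\av V=0$ and $V\not\equiv0$. Then $\av{V^2}\geq G(\mu(V))$,
with equality if and only if $V$ is a translate of some $V_\kappa$. Moreover,
$\mu(V_\kappa)=\mu_\kappa$.
\end{pro}

\begin{proof}
Let $\mu=\mu(V)$ and let $w$ be the ground state, so that $w''+Vw=\mu w$. The
Riccati (or Miura) substitution $\sigma=-w'/w$ gives $\av\sigma=0$ and
\begin{equation}\label{miura}
V=\sigma'-\sigma^2+\mu .
\end{equation}
Averaging, we find $\mu=\av{\sigma^2}$. This is positive because $V\not\equiv0$,
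so $\mu=\mu_\kappa$ for some $\kappa$. As $\sigma'(\sigma^2-\mu)$ is the derivative
of a periodic function,
\[
\av{V^2}=\av{\sigma'^2}+\av{(\sigma^2-\mu)^2}=\av{\sigma'^2+\sigma^4}-\mu^2 .
\]
By Lemma \ref{Lquartic} and \eqref{energy} this is at least $G_\kappa$, with
equality exactly when $\sigma$ is a translate of $\sigma_\kappa$. Finally,
\[
-W_\kappa'/W_\kappa=\sigma_\kappa,\qquad
\sigma_\kappa'-\sigma_\kappa^2=\tfrac12\gamma^2(W_\kappa^2-1-\kappa^2).
\]
Hence for $\sigma=\sigma_\kappa$ the right-hand side of \eqref{miura} is
$V_\kappa$, and $W_\kappa$ is a positive eigenfunction of $d^2/dy^2+V_\kappa$ with
eigenvalue $\mu_\kappa$.
\end{proof}

The following property is the reason why concentrating the energy does not pay
in the plane.

\begin{pro}\label{Pconvex}
The function $G$ is increasing and convex, $G'(\mu_\kappa)=D_\kappa$ and
$G'(0)=4\pi^2/L^2$. Consequently $m(r)=G^{-1}(r^2)$, and $\Lambda_B$ is convex for
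every $B>0$.
\end{pro}

\begin{proof}
Let a dot denote $d/d\kappa$. All the functions $\sigma_\kappa$ have period $L$,
so \eqref{sn} gives
\[
\frac d{d\kappa}\av{\sigma_\kappa'^2+\sigma_\kappa^4}
=2\av{(-\sigma_\kappa''+2\sigma_\kappa^3)\dot\sigma_\kappa}
=2\nu\av{\sigma_\kappa\dot\sigma_\kappa}=\nu\dot\mu_\kappa .
\]
By \eqref{energy},
\[
G'(\mu_\kappa)=\nu-2\mu_\kappa=D_\kappa=\frac{16}{L^2}\big(2EK-(1-\kappa^2)K^2\big).
\]
The standard formulas
\[
\dot E=\frac{E-K}\kappa,\qquad \dot K=\frac{E-(1-\kappa^2)K}{\kappa(1-\kappa^2)}
\]
show that the derivative of $(1-\kappa^2)K^2$ is $2K\dot E$. Therefore
\[
\dot D_\kappa=\frac{32}{L^2}E\dot K>0 .
\]
Since $D_\kappa\to4\pi^2/L^2$ as $\kappa\to0$, the assertions on $G$ follow.
Proposition \ref{Phill} now gives $m(r)=G^{-1}(r^2)$.

Thus $\Lambda_B$ is the inverse of the decreasing function
$s(\Lambda)=G(B-\Lambda^2)/\Lambda^2$, defined for $0<\Lambda\leq\sqrt B$. The
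derivative
\[
s'(\Lambda)=-\frac{2G'(B-\Lambda^2)}{\Lambda}-\frac{2G(B-\Lambda^2)}{\Lambda^3}
\]
is increasing, because $G$ and $G'$ are nonnegative and increasing. The inverse
of a decreasing convex function is convex.
\end{proof}

We record two more facts. Let $r=\sqrt{G_\kappa}$ and let $w$ be the ground state
of $V_\kappa$. For every $r'>0$ we have
$m(r')\geq(r'/r)\av{V_\kappa w^2}-\av{w'^2}$, with equality at $r'=r$. Hence
\begin{equation}\label{H}
rm'(r)=\av{V_\kappa w^2},\qquad H(r):=rm'(r)-m(r)=\av{w'^2}>0 .
\end{equation}
In particular $m(r)/r$ is strictly increasing. The function $H$ is nondecreasing
because $m$ is convex. Secondly, every $w\in H^1(\T)$ with $\av{w^2}=1$ satisfies
\begin{equation}\label{osc}
\max w^2-\min w^2\leq\frac12\int_0^L|(w^2)'|\,dy\leq L\av{w'^2}^{1/2}.
\end{equation}

\section{The linear eigenvalue problem}

\subsection{Basic estimates}

Here $N\geq2$ is arbitrary and $q\in\mathcal Q(\ell)$. If $\psi$ is the
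eigenfunction in \eqref{eig}, then $\Psi=e^{-\xi\cdot z}\psi$ satisfies
\begin{equation}\label{Psi}
\Delta\Psi-q\cdot\nabla\Psi+\alpha\Psi=k(\xi,q)\Psi .
\end{equation}

\begin{lem}\label{Lupper}
Let $\phi\in C^1(\R^N)$ be such that $\phi(z)-\xi\cdot z$ is periodic. Then there
is a positive periodic $C^1$ function $w$ with
\[
k(\xi,q)\Av{w^2}=\Av{(\alpha+|\nabla\phi|^2+q\cdot\nabla\phi)w^2-|\nabla w|^2}.
\]
\end{lem}

\begin{proof}
The function $w=e^\phi\Psi$ is periodic, and $e^\phi\nabla\Psi=\nabla w-w\nabla\phi$.
Multiply \eqref{Psi} by $e^\phi w$ and integrate over a cell. The field
$e^\phi w\nabla\Psi$ is periodic, so there are no boundary terms, and
\[
\Av{e^\phi w\Delta\Psi}=-\Av{(\nabla w+w\nabla\phi)\cdot(\nabla w-w\nabla\phi)}
=\Av{|\nabla\phi|^2w^2-|\nabla w|^2}.
\]
The drift term equals $\Av{w^2q\cdot\nabla\phi}-\Av{wq\cdot\nabla w}$, and the last
average vanishes because $\nabla\cdot q=0$.
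\end{proof}

\begin{lem}\label{Llower}
Let $\rho>0$ be a smooth periodic function and $J$ a smooth periodic
divergence-free field. Then
\[
k(\xi,q)\Av\rho\ \geq\ \xi\cdot\Av J+\Av{\alpha\rho-|J-\rho q-\nabla\rho|^2/(4\rho)} .
\]
\end{lem}

\begin{proof}
The periodic field $P=\nabla\log\Psi=-\xi+\nabla\log\psi$ satisfies
\[
k(\xi,q)=\nabla\cdot P+|P|^2-q\cdot P+\alpha,\qquad \Av{J\cdot P}=-\xi\cdot\Av J .
\]
Multiplying the first identity by $\rho$, averaging and adding the second, we
obtain
\[
k(\xi,q)\Av\rho-\xi\cdot\Av J=\Av{\rho|P|^2+(J-\rho q-\nabla\rho)\cdot P+\alpha\rho}.
\]
It remains to complete the square in $P$.
\end{proof}

\subsection{A sharp bound for $k(\xi,q)$ in the plane}

We apply Lemma \ref{Lupper} with a weight whose slope is small where the flow is
strong. The slope is chosen so that all cross-sections obey the same bound.

\begin{pro}\label{Pdisp}
Let $N=2$ and $q\in\mathcal Q(\ell)$. Let $\tilde m$ be the function $m$ of Section
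3 with $L$ replaced by $\ell$. Then for all $\xi\in\R^2$,
\begin{equation}\label{disp}
k(\xi,q)\leq\alpha+|\xi|^2+m\big(|\xi_1|\,\|q_1\|_2\big)
+\tilde m\big(|\xi_2|\,\|q_2\|_2\big).
\end{equation}
\end{pro}

\begin{proof}
Put $s(x)=\av{q_1(x,\cdot)^2}$ and $B_1=\xi_1^2+m(|\xi_1|\|q_1\|_2)$. We claim that
there is a continuous $\ell$-periodic function $\eta_1$ with mean $\xi_1$ such that
\begin{equation}\label{eta}
\eta_1(x)^2+m\big(|\eta_1(x)|\sqrt{s(x)}\,\big)\leq B_1\quad\hbox{for all }x .
\end{equation}
If $\xi_1=0$, take $\eta_1=0$. Otherwise $\Lambda_{B_1}(s(x))$ satisfies \eqref{eta}
with equality. By Proposition \ref{Pconvex} and Jensen's inequality, its mean is
at least $\Lambda_{B_1}(\|q_1\|_2^2)=|\xi_1|$. Multiplying it by a suitable constant
in $[-1,1]$ proves the claim.

Let $w$ be any periodic $C^1$ function. For fixed $x$ the potential
$\eta_1(x)q_1(x,\cdot)$ has zero mean by \eqref{flux}. The definition of $m$ and
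\eqref{eta} therefore give
\[
\av{(\eta_1^2+\eta_1q_1)w^2-w_y^2}\leq B_1\av{w^2}.
\]
Averaging in $x$, we get
\begin{equation}\label{slice1}
\Av{(\eta_1^2+\eta_1q_1)w^2-w_y^2}\leq B_1\Av{w^2}.
\end{equation}
The component $q_2$ has zero mean on every horizontal line, so we may exchange
the roles of $x$ and $y$. This yields an $L$-periodic function $\eta_2(y)$ with
mean $\xi_2$ such that
\begin{equation}\label{slice2}
\Av{(\eta_2^2+\eta_2q_2)w^2-w_x^2}\leq B_2\Av{w^2},\qquad
B_2=\xi_2^2+\tilde m(|\xi_2|\|q_2\|_2).
\end{equation}
Now use Lemma \ref{Lupper} with $\phi=\int_0^x\eta_1+\int_0^y\eta_2$, and add
\eqref{slice1} and \eqref{slice2}. The result is $k(\xi,q)\leq\alpha+B_1+B_2$.
\end{proof}

\section{Maximizing the minimal speed}

\subsection{Proof of Theorem \ref{T1} and Corollary \ref{C1}}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $F(\lambda)=\alpha+\lambda^2+m(A\lambda)$. The quotient $F(\lambda)/\lambda$
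tends to $\infty$ as $\lambda\to0$ and as $\lambda\to\infty$, and
\[
\lambda F'(\lambda)-F(\lambda)=\lambda^2+H(A\lambda)-\alpha
\]
is strictly increasing. So $F(\lambda)/\lambda$ has exactly one critical point
$\lambda_*$, which is its minimum point. If we write $A\lambda=\sqrt{G_\kappa}$,
then $m(A\lambda)=\mu_\kappa$ and $m'(A\lambda)=2\sqrt{G_\kappa}/D_\kappa$ by
Proposition \ref{Pconvex}. The equation for $\lambda_*$ thus becomes
\eqref{kappa}, and $F'(\lambda_*)=\bar c$. Hence \eqref{kappa} has a unique
solution, and
\begin{equation}\label{cbar}
\bar c=\frac{F(\lambda_*)}{\lambda_*}=\min_{\lambda>0}\frac{F(\lambda)}\lambda,
\qquad \lambda_*h=V_\kappa,\qquad\|h\|_2=A .
\end{equation}

Let $q\in\mathcal Q(\ell)$ and $\|q\|_2\leq A$. By \eqref{cstar} and \eqref{disp},
\begin{equation}\label{chain}
\lambda_*c^*(q)\leq k(\lambda_*e_1,q)\leq\alpha+\lambda_*^2+m(\lambda_*\|q_1\|_2)
\leq F(\lambda_*)=\lambda_*\bar c .
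\end{equation}
Suppose that $c^*(q)=\bar c$. Since $m$ is strictly increasing, \eqref{chain}
forces $\|q_1\|_2=A$. Hence $q_2=0$, and incompressibility shows that $q_1$
depends only on $y$. By \eqref{shear} and \eqref{chain},
$\mu(\lambda_*q_1)=m(\lambda_*A)=\mu_\kappa$. Since
$\av{(\lambda_*q_1)^2}=G_\kappa$, Proposition \ref{Phill} shows that
$\lambda_*q_1$ is a translate of $V_\kappa$. Thus $q_1$ is a translate of $h$.

Conversely, let $w$ be the ground state of $V_\kappa$. From \eqref{H},
$F'(\lambda_*)=\bar c$ and the equation for $\lambda_*$ we get
\begin{equation}\label{ground}
\av{hw^2}=\bar c-2\lambda_*,\qquad\av{w'^2}=\alpha-\lambda_*^2 .
\end{equation}
Using $w$ as a test function in \eqref{shear}, we find for $q=(h(y),0)$ and every
$\lambda>0$ that
\[
k(\lambda e_1,q)\geq\alpha+\lambda^2+\lambda\av{hw^2}-\av{w'^2}
=\lambda\bar c+(\lambda-\lambda_*)^2 .
\]
Therefore $c^*(q)=\bar c$. Translations do not change the speed, so (i) is proved.

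Now let $\ell=L$, so that $\tilde m=m$. If $e$ is parallel to an axis, (ii) follows
from (i) by a rotation. Otherwise let $e=(\cos\theta,\sin\theta)$ and put
\[
r=\lambda_*A,\qquad r_1=\lambda_*|\cos\theta|\,\|q_1\|_2,\qquad
r_2=\lambda_*|\sin\theta|\,\|q_2\|_2 .
\]
Then $r_1,r_2<r$, and $r_1+r_2\leq r$ by the Cauchy--Schwarz inequality. Since
$m(r)/r$ is strictly increasing, $m(r_1)+m(r_2)<m(r)$. By \eqref{disp},
$k(\lambda_*e,q)<F(\lambda_*)$, and so $c^*(q,e)<\bar c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Proposition \ref{Pconvex} gives $m(r)\leq r^2L^2/(4\pi^2)$, and the first bound
follows from \eqref{cbar}. Let $w$ be as in \eqref{ground}. Then
$\lambda_*^2\leq\alpha$ and $\av{w'^2}\leq\alpha$. By \eqref{osc},
\[
\|w^2-1\|_2^2=\av{w^2(w^2-1)}\leq\max w^2-1\leq L\sqrt\alpha .
\]
Hence $\bar c=2\lambda_*+\av{h(w^2-1)}\leq2\sqrt\alpha+A(\alpha L^2)^{1/4}$.
\end{proof}

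\subsection{Proof of Theorem \ref{T3}}

We first describe the flows used for the lower bound. A \textbf{stage} is a
triple $(v,w,\zeta)$ with $v,w\in C^\infty(\T)$ and $\zeta\in\R$ such that
\[
\av v=0,\qquad w>0,\qquad\av{w^2}=1,\qquad\av{vw^2}+\zeta>0 .
\]
Its cost $s$, time $\tau$ and action $a$ are
\[
s=\av{|v|^p},\qquad\tau=\frac1{\av{vw^2}+\zeta},\qquad
a=\tau\Big(\av{|\nabla w|^2}+\frac{\zeta^2}4-\alpha\Big).
\]
A \textbf{mixture} is a finite family of stages with weights $\theta_i>0$,
$\sum\theta_i=1$. We write $\bar s,\bar\tau,\bar a$ for the weighted means of
$s_i,\tau_i,a_i$.

\begin{lem}\label{Lmix}
If a mixture satisfies $\bar s<A^p$ and $\bar a<0$, then $S_p(A)\geq1/\bar\tau$.
\end{lem}

\begin{proof}
For large $\ell$ choose smooth $\ell$-periodic functions $\chi_i(x)\geq0$ with
$\sum\chi_i=1$, such that $\chi_i=1$ on an interval of length $\theta_i\ell-1$ in
each period and $\chi_i'$ is bounded independently of $\ell$. Put
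$j_i=\tau_iw_i^2(v_i+\zeta_i)$, so that $\av{j_i}=1$. Define
\[
\begin{gathered}
q=\sum_i\big(\chi_iv_i,\,-\chi_i'\,\nabla_y\Delta_y^{-1}v_i\big),\qquad
\rho=\sum_i\chi_i\tau_iw_i^2,\\
J=\sum_i\big(\chi_ij_i,\,-\chi_i'\,\nabla_y\Delta_y^{-1}(j_i-1)\big),
\end{gathered}
\]
where $\Delta_y^{-1}$ acts on functions of zero mean on $\T$. Then
$q\in\mathcal Q(\ell)$, $\nabla\cdot J=\sum\chi_i'=0$ and $\Av{J\cdot e_1}=1$.

Inside the interval where $\chi_i=1$ we have $q=(v_i,0)$ and
$J-\rho q-\nabla\rho=(\zeta_i\rho,-\nabla_y\rho)$. Hence on that interval
\[
\av{|q|^p}=s_i,\qquad\av\rho=\tau_i,\qquad
\av{|J-\rho q-\nabla\rho|^2/(4\rho)-\alpha\rho}=a_i .
\]
The rest of the period has bounded length, and $q,J,\rho,1/\rho,\nabla\rho$ are
bounded independently of $\ell$. So the cell averages of these three quantities
tend to $\bar s,\bar\tau,\bar a$ as $\ell\to\infty$. For large $\ell$ we thus have
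$\|q\|_p\leq A$, and Lemma \ref{Llower} gives $k(\lambda e_1,q)\Av\rho\geq\lambda$
for all $\lambda>0$. Therefore $c^*(q)\geq1/\Av\rho$, which tends to $1/\bar\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $q\in\mathcal Q(\ell)$, $\|q\|_p\leq A$ and $B>0$. Put
$s(x)=\av{|q_1(x,\cdot)|^p}$ and $\eta(x)=\Lambda_B(s(x))$, and let $\lambda$ be the
mean of $\eta$. Since $\widehat\Lambda_B$ is convex, nonincreasing and below
$\Lambda_B$, we have $\lambda\geq\widehat\Lambda_B(A^p)$. By \eqref{flux} and
Definition \ref{DefLambda}, on each cross-section
\[
\av{(\eta^2+\eta q_1)w^2-|\nabla_yw|^2}\leq B\av{w^2}.
\]
Lemma \ref{Lupper} with $\phi=\int_0^x\eta$ gives $k(\lambda e_1,q)\leq\alpha+B$.
This proves the inequality ``$\leq$'' in \eqref{formula}. In particular
$S:=S_p(A)$ is finite, and $S\geq c^*(0)>0$.

For the converse, let $\mathcal K\subset\R^2$ be the set of pairs
$(\bar\tau,\bar a)$ of all mixtures with $\bar s<A^p$. It is convex, and by Lemma
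\ref{Lmix} it does not meet the open quadrant $\{\tau<1/S,\ a<0\}$. Separating the
two sets by a line, we find $\beta_1,\beta_2\geq0$, not both zero, with
$\beta_1\bar\tau+\beta_2\bar a\geq\beta_1/S$ on $\mathcal K$. For the single stage
$(0,1,\zeta)$ this reads
\[
\frac{\beta_1-\alpha\beta_2}{\zeta}+\frac{\beta_2\zeta}4\geq\frac{\beta_1}S
\qquad(\zeta>0).
\]
Letting $\zeta\to\infty$ shows that $\beta_2\neq0$, so we may take $\beta_2=1$.
Letting $\zeta\to0$ then shows that $B:=\beta_1-\alpha$ is positive. Thus
\begin{equation}\label{sep}
\bar a+(\alpha+B)\bar\tau\geq\frac{\alpha+B}S\qquad\hbox{whenever }\bar s<A^p .
\end{equation}

Let $s\geq0$, $\ep>0$ and $\lambda'=\Lambda_B(s)+\ep$. By the definition of $m_p$
there is a smooth $v$ with $\av v=0$, $\av{|v|^p}\leq s$ and
$\lambda'^2+\mu(\lambda'v)>B$. Choose $\lambda\in(0,\lambda')$ with
$\lambda^2+\mu(\lambda v)=B$, and let $w$ be the ground state of $\lambda v$. Then
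\[
0<\av{|\nabla w|^2}+\lambda^2+B=\lambda\big(\av{vw^2}+2\lambda\big).
\]
Hence $(v,w,2\lambda)$ is a stage of cost at most $s$, and
\[
a+(\alpha+B)\tau=\lambda<\Lambda_B(s)+\ep .
\]
We insert mixtures of such stages into \eqref{sep} and let $\ep\to0$. This shows
that $\sum\theta_i\Lambda_B(s_i)\geq(\alpha+B)/S$ whenever $\sum\theta_is_i<A^p$.
Therefore $\widehat\Lambda_B(s)\geq(\alpha+B)/S$ for $s<A^p$. The convex function
$\widehat\Lambda_B$ is continuous on $(0,\infty)$, so the same holds at $s=A^p$.
This is the inequality ``$\geq$'' in \eqref{formula}.
\end{proof}

\subsection{Proof of Corollaries \ref{C3} and \ref{C2}}

By \eqref{cstar} and \eqref{shear},
\begin{equation}\label{shbound}
S_p^{\rm sh}(A)\leq\inf_{\lambda>0}\frac{\alpha+\lambda^2+m_p(A\lambda)}\lambda .
\end{equation}

\begin{proof}[Proof of Corollary \ref{C3}]
Let $\av V=0$, $\|V\|_1\leq r$ and $\av{w^2}=1$. By \eqref{osc},
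\[
\av{Vw^2-w'^2}\leq\frac r2(\max w^2-\min w^2)-\av{w'^2}
\leq\frac{rL}2\av{w'^2}^{1/2}-\av{w'^2}\leq\frac{r^2L^2}{16}.
\]
Let $v_n$ be mollifications of the measure in the statement, with $\av{v_n}=0$ and
$\|v_n\|_1=A$. For $\beta>0$ let $w$ be the multiple of $e^{-\beta|y|}$,
$|y|\leq L/2$, with $\av{w^2}=1$. Then $\av{w'^2}=\beta^2$ and
$\av{v_nw^2}\to AL\beta/2=2a\beta$. Taking $V=rv_n/A$ and $\beta=rL/4$, we conclude
that
\begin{equation}\label{m1}
m_1(r)=r^2L^2/16 .
\end{equation}
For $\beta<\sqrt\alpha$, the same test function in \eqref{shear} gives
\[
\liminf_{n\to\infty}c^*((v_n,0))\geq2\sqrt{\alpha-\beta^2}+2a\beta .
\]
The maximum of the right-hand side is $2\sqrt{\alpha(1+a^2)}$. By \eqref{m1} this
equals the bound \eqref{shbound}, which proves the assertions on $S_1^{\rm sh}$.

By \eqref{m1}, $\Lambda_B(s)=\sqrt B\,\omega(sL/4)$ with
$\omega(a)=(1+a^2)^{-1/2}$. So \eqref{formula} gives
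$S_1(A)=2\sqrt\alpha/\widehat\omega(a)$, where $\widehat\omega$ is the greatest convex
function below $\omega$ on $[0,\infty)$. The function $\omega$ is strictly concave
on $[0,1/\sqrt2]$ and strictly convex on $[1/\sqrt2,\infty)$. Since $1+g=g^2$, its
tangent at $a=\sqrt g$ is the line $1-g^{-5/2}a$, which passes through
$(0,\omega(0))$. Hence $\widehat\omega(a)=1-g^{-5/2}a<\omega(a)$ for $0<a<\sqrt g$,
and $\widehat\omega(a)=\omega(a)$ for $a\geq\sqrt g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
Rescaling space by $L$ and time by $L^2$ replaces $(L,\alpha,A)$ by
$(1,\alpha L^2,AL)$, so we may take $L=1$.

Let $r_0>0$ be such that $m_0:=m_p(r_0)<\alpha/2$. For $B\in[\alpha/2,2\alpha]$ put
$s_B=r_0^p(B-m_0)^{-p/2}$. Then
\[
\Lambda_B(s_B)=\sqrt{B-m_0}\leq\sqrt B\Big(1-\frac{m_0}{2B}\Big).
\]
For small $A$ we have $A^p\leq s_B$ for all these $B$, and the chord over $[0,s_B]$
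gives
\[
\widehat\Lambda_B(A^p)\leq\sqrt B\Big(1-\frac{m_0A^p}{2Bs_B}\Big).
\]
For $B\notin[\alpha/2,2\alpha]$ the quotient in \eqref{formula} is at least
$(\alpha+B)/\sqrt B\geq3\sqrt{\alpha/2}>2\sqrt\alpha$. Consequently, for small $A$,
\begin{equation}\label{gain}
S_p(A)\geq2\sqrt\alpha+\sqrt\alpha\,A^p\,\frac{m_0}{r_0^p}\,
\min_{\alpha/2\leq B\leq2\alpha}\frac{(B-m_0)^{p/2}}B .
\end{equation}

(i) Here $m_p\leq m_1$, so $S_p^{\rm sh}(A)\leq2\sqrt\alpha+O(A^2)$ by
\eqref{shbound} and \eqref{m1}. Since $p<2$, the claim follows from \eqref{gain}
with any small $r_0$.

(ii) Now $\T$ is the unit square torus. Let $\av V=0$, $\|V\|_2\leq r$,
$\av{w^2}=1$ and $\tilde w=w-\av w$. The Poincar\'e and Sobolev inequalities give
\begin{equation}\label{small}
\av{Vw^2}\leq2r\|\tilde w\|_2+r\|\tilde w\|_4^2
\leq\frac r\pi\|\nabla w\|_2+Cr\|\nabla w\|_2^2 .
\end{equation}
Hence $m_2(r)\leq r^2/(4\pi^2)+O(r^3)$ as $r\to0$. Taking $\lambda=\sqrt\alpha$ in
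\eqref{shbound}, we obtain
\begin{equation}\label{sh3}
S_2^{\rm sh}(A)\leq2\sqrt\alpha+\frac{\sqrt\alpha\,A^2}{4\pi^2}+O(A^3)
\qquad(A\to0).
\end{equation}
On the other hand, let $w^2=(2\pi\ep^2)^{-1}e^{-|y|^2/(2\ep^2)}$ on
$[-\frac12,\frac12]^2$. As $\ep\to0$,
\[
\av{w^2}\to1,\qquad\av{w^4}\sim\frac1{4\pi\ep^2},\qquad
\av{|\nabla w|^2}\sim\frac1{2\ep^2}.
\]
Take $\ep=2\sqrt\pi/r$, and let $V$ be the positive multiple of $w^2-\av{w^2}$ with
$\|V\|_2=r$. Then $\av{Vw^2}\sim r^2/(4\pi)$ and
$\av{|\nabla w|^2}\sim r^2/(8\pi)$, so
\[
\liminf_{r\to\infty}\frac{m_2(r)}{r^2}\geq\frac1{8\pi}>\frac1{4\pi^2}.
\]
Fix $r_0$ with $m_0/r_0^2>1/(4\pi^2)$. If $\alpha$ is so large that
$(1-2m_0/\alpha)m_0/r_0^2>1/(4\pi^2)$, then the right-hand side of \eqref{gain}
exceeds that of \eqref{sh3} for small $A$.
\end{proof}

\section{Non-periodic and time-dependent flows}

In this section $N=2$, $p=2$ and, after rescaling, $L=1$. The functions $m$ and
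$H$ are those of Section 3, and $\lambda_*$ is as in \eqref{cbar}. We need the
following lemma, which is proved in Section 7.

\begin{lem}\label{Ltorus}
There is $r_*>0$ with the following property. If $Q$ is a $C^1$ divergence-free
field of zero mean on $\R^2/\Z^2$ and $\|Q\|_2\leq r\leq r_*$, then
\[
\Av{Q_1w^2-|\nabla w|^2}\leq m(r)\Av{w^2}\qquad\hbox{for all }w\in H^1(\R^2/\Z^2).
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{T2}]
Put $B=\lambda_*^2+m(A\lambda_*)$, so that $\alpha+B=\lambda_*\bar c$ and
$\Lambda_B(A^2)=\lambda_*$. Suppose that we have found $\phi\in C^1(\R)$, with $\phi'$
between two positive constants, such that
\begin{equation}\label{slope}
\liminf_{x\to+\infty}\phi(x)/x\geq\lambda_*
\end{equation}
and, for all $t$ and all $w\in H^1(\R\times\T)$,
\begin{equation}\label{form}
\int_{\R\times\T}\big((\phi'^2+\phi'q_1)w^2-|\nabla w|^2\big)
\leq B\int_{\R\times\T}w^2 .
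\end{equation}
We show that $q$ then has spreading speed at most $\bar c$.

Let $\bar u$ solve $\bar u_t+q\cdot\nabla\bar u=\Delta\bar u+\alpha\bar u$, with smooth
nonnegative initial data that depend only on $x$, equal $1$ for $x\leq x_0$ and
vanish for $x\geq x_0+1$. Then $\bar u$ is periodic in $y$, and $u\leq\bar u$. On
bounded time intervals $\bar u$ and $\nabla\bar u$ are bounded and decay faster than
any exponential as $x\to+\infty$. This follows from comparison with multiples of
$e^{-\beta x+C_\beta t}$ and from parabolic estimates. So we may repeat the
computation of Lemma \ref{Lupper} for $w=e^\phi\bar u$ on $\R\times\T$, and we get
\[
\frac12\frac d{dt}\int w^2=\int\big((\alpha+\phi'^2+\phi'q_1)w^2-|\nabla w|^2\big)
\leq\lambda_*\bar c\int w^2 .
\]
Thus the $L^2$ norm of $e^\phi\bar u(t,\cdot)$ is at most $Ce^{\lambda_*\bar ct}$. Since
$q$ and $\phi'$ are bounded, the local $L^2$--$L^\infty$ estimate for parabolic
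equations gives
\[
u(t,x,y)\leq\bar u(t,x,y)\leq Ce^{\lambda_*\bar ct-\phi(x)}\qquad(t\geq1).
\]
By \eqref{slope} this tends to $0$ uniformly in $x\geq c't$ when $c'>\bar c$.

(i) Take $\phi(x)=\int_0^x\Lambda_B(s(x'))\,dx'$. As in the proof of \eqref{slice1},
the inequality \eqref{form} holds on each cross-section. By Proposition
\ref{Pconvex} and Jensen's inequality,
$\phi(X)/X\geq\Lambda_B\big(X^{-1}\int_0^Xs\big)$, which gives \eqref{slope}.

(ii) Let $\delta\leq H(r_*)$. If $\alpha\leq\delta$, then
$H(A\lambda_*)=\alpha-\lambda_*^2<H(r_*)$, so $A\lambda_*<r_*$ whatever the value of
$A$. Take $\phi=\lambda_*x$. Given $w\in C_c^\infty(\R\times\T)$, put
\[
W(x,y)=\Big(\sum_{j\in\Z}w(x+j,y)^2\Big)^{1/2}.
\]
This function is periodic and Lipschitz, and
$|\nabla W|^2\leq\sum_j|\nabla w(x+j,y)|^2$ almost everywhere. Lemma \ref{Ltorus},
applied to $W$ with $Q=\lambda_*q(t,\cdot)$ and $r=A\lambda_*$, gives \eqref{form}
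for $w$. The general case follows by density.

(iii) Using a compactly supported stream function, fix a smooth divergence-free
field $Q$ on $\R^2$ with zero integral that is supported in $\{|z|<2\}$ and equals
$e_1$ on $\{|z|\leq1\}$. Let $R=3/\sqrt\alpha$, with $\alpha$ so large that $4R<1$.
Put
\[
q(t,z)=c\sum_{j\in\Z^2}Q\Big(\frac{z-cte_1-j}R\Big),\qquad
c=\frac AR\Big(\int_{\R^2}|Q|^2\Big)^{-1/2}.
\]
This flow is periodic in $t$ and $z$, has zero mean, and $\|q(t,\cdot)\|_2=A$.

Let $\Phi>0$ be the first Dirichlet eigenfunction of the disc $\{|z|<R\}$. Its
eigenvalue is less than $6/R^2<\alpha$. Since $q=ce_1$ on the moving disc
$\{|z-cte_1|<R\}$, the function $\ep\Phi(z-cte_1)$ is a subsolution of \eqref{eq}
there when $\ep$ is small. The solution with $u_0=\ep\Phi$, extended by zero,
therefore satisfies $u(t,ct,0)\geq\ep\Phi(0)$ for all $t$. Now $c$ is an absolute
constant times $A\sqrt\alpha$, whereas $\bar c\leq A(2+\alpha^{1/4})$ for
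$A\geq\sqrt\alpha$ by Corollary \ref{C1}. Hence $c>\bar c$ if $\alpha\geq1/\delta$ and
$\delta$ is small enough.
\end{proof}

\section{Proof of the lemmas}

\subsection{Proof of Lemma \ref{Lquartic}}

A minimizer $\sigma$ exists because $H^1(\T)$ is compactly embedded in $C(\T)$. It
is not constant, so the two constraints are independent at $\sigma$. Hence there
are Lagrange multipliers $b_1,b_2$ with
\[
\sigma''=2\sigma^3+b_2\sigma+b_1 .
\]
Thus $\sigma$ is smooth and $\sigma'^2=P(\sigma)$, where
$P(X)=X^4+b_2X^2+2b_1X+b_0$ for some $b_0$.

Let $[X_2,X_3]$ be the range of $\sigma$. On this interval $P\geq0$, and $P$
vanishes at both ends. A multiple root of $P$ in $[X_2,X_3]$ would give a point
where $\sigma'=\sigma''=0$, and $\sigma$ would be constant by uniqueness for the
differential equation. So $P>0$ on $(X_2,X_3)$, and $X_2,X_3$ are simple roots. It
follows that $P$ has two more real roots $X_1<X_2$ and $X_4>X_3$. The four roots
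have sum zero. With
\[
b=\tfrac12(X_2+X_3),\qquad a=\tfrac12(X_3-X_2),\qquad R=\tfrac12(X_4-X_1),
\]
we can therefore write
\[
P(X)=\big(a^2-(X-b)^2\big)\big(R^2-(X+b)^2\big).
\]
The function $\sigma$ oscillates monotonically between $X_2$ and $X_3$, so the
constraint $\av\sigma=0$ means that
\[
0=\int_{X_2}^{X_3}\frac{X\,dX}{\sqrt{P(X)}}
=\int_0^\pi\frac{b+a\cos\theta}{\sqrt{R^2-(2b+a\cos\theta)^2}}\,d\theta .
\]
Suppose that $b>0$. The term $b$ in the numerator contributes a positive amount.
So does the term $a\cos\theta$, because for $0<\theta<\pi/2$ the denominator is
smaller at $\theta$ than at $\pi-\theta$. This is a contradiction, and $b<0$ is
excluded in the same way.

Hence $b=0$ and $\sigma'^2=(a^2-\sigma^2)(R^2-\sigma^2)$ with $0<a<R$. Therefore
$\sigma(y)=a\sn(R(y-y_0))$ with modulus $\tilde\kappa=a/R$. Its least period is
$4K(\tilde\kappa)/R$, and this equals $L/j$ for some integer $j\geq1$. If $j\geq2$,
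then $\sigma(y/j)$ is $L$-periodic, has the same distribution of values as
$\sigma$, and has a smaller value of $\av{\sigma'^2}$. This contradicts minimality.
So $j=1$, and $\sigma$ is a translate of $\sigma_{\tilde\kappa}$. Finally,
$\mu_{\tilde\kappa}=\av{\sigma^2}=\mu_\kappa$ gives $\tilde\kappa=\kappa$. \qed

\subsection{Proof of Lemma \ref{Ltorus}}

The letter $C$ denotes absolute constants. We may assume that $\Av{w^2}=1$ and that
\[
I:=\Av{Q_1w^2-|\nabla w|^2}\geq0 .
\]
Then \eqref{small}, applied on $\R^2/\Z^2$ with $V=Q_1$, shows that
$\|\nabla w\|_2\leq Cr$ for small $r$.

Write $w=\bar w(y)+\tilde w$ and $Q=\bar Q(y)+\tilde Q$, where now the bar denotes
the average in $x$. Put
\[
w_0=\Av w,\qquad\bar r=\|\bar Q_1\|_2,\qquad\tilde r=\|\tilde Q\|_2,\qquad
d=\|\nabla\tilde w\|_2 .
\]
Then $|w_0|\leq1$, $\bar r^2+\tilde r^2\leq r^2$ and
$\|\bar w-w_0\|_\infty\leq\|\bar w'\|_2\leq Cr$. Expanding $I$, we get
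\[
I=\av{\bar Q_1\bar w^2-\bar w'^2}+2w_0\Av{\tilde Q_1\tilde w}
+2\Av{\tilde Q_1(\bar w-w_0)\tilde w}+\Av{Q_1\tilde w^2}-d^2 .
\]
The first term is at most $m(\bar r)$, because $\av{\bar Q_1}=0$ and
$\av{\bar w^2}\leq1$. By the Poincar\'e and Sobolev inequalities, the third term is
at most $Cr\tilde rd$ and the fourth is at most $Crd^2$.

For the second term we use Fourier series. Incompressibility gives
$|\widehat Q_1(n)|=|n_2|\,|\widehat Q(n)|/|n|$ for $n\in\Z^2\setminus\{0\}$, and
$|n_2|/|n|^2\leq1/2$ when $n_1\neq0$. Hence
\[
|\Av{\tilde Q_1\tilde w}|\leq\sum_{n_1\neq0}\frac{|n_2|}{2\pi|n|^2}\,|\widehat Q(n)|
\cdot2\pi|n|\,|\widehat w(n)|\leq\frac{\tilde rd}{4\pi}.
\]
Altogether, for small $r$,
\[
I\leq m(\bar r)+\Big(\frac1{2\pi}+Cr\Big)\tilde rd-(1-Cr)d^2
\leq m(\bar r)+\frac{\tilde r^2}{8\pi^2}.
\]
By Proposition \ref{Pconvex}, $G'(m(r))\leq8\pi^2$ for small $r$, and the convexity
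of $G$ gives
\[
\tilde r^2\leq G(m(r))-G(m(\bar r))\leq8\pi^2\big(m(r)-m(\bar r)\big).
\]
Therefore $I\leq m(r)$. \qed

\end{document}
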